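\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Asymp}{Asymp}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\VinBun}{VinBun}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
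\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Zb}{\overline{Z}}

\begin{document}

\title[Nearby cycles and Bernstein asymptotics]{Nearby cycles and Bernstein asymptotics for spherical varieties at arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine spherical variety for a split reductive group $G$ over a finite field. A dominant cocharacter of $G$ defines a one-parameter degeneration of the moduli stack of $G$-bundles on a curve with a section of $X$. When $X$ is a group, this is the Drinfeld-Lafforgue-Vinberg degeneration. Sakellaridis has conjectured that the nearby cycles of such a degeneration compute the asymptotics map of harmonic analysis. We prove this conjecture for all of these degenerations, under an explicit condition which holds for each $X$ in large characteristic, and for groups in every characteristic.

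We then treat ramified sheaves. The conjectured identity holds for all Iwahori-equivariant complexes, but fails at the first principal congruence level. We show that it holds at every depth for complexes adapted to a Bushnell-Kutzko cover. If the characteristic does not divide the order of the Weyl group, these complexes account for all locally constant functions of compact support. In this sense nearby cycles categorify the entire asymptotics map, which answers a question of Bezrukavnikov and Kazhdan.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\ssec{Overview}

\sssec{\textbf{The asymptotics map}}
Let $G$ be a split reductive group over a finite field $\kk$ of characteristic $p$, let $F=\kk(\!(t)\!)$, and let $X$ be an affine spherical $G$-variety with open orbit $X^\bullet$. In each direction towards infinity, $X^\bullet$ is approximated by a simpler homogeneous space $X_0^\bullet$, called a \emph{boundary degeneration}. The \emph{asymptotics map}
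$$\Asymp:\ C_c^\infty(X^\bullet(F))\ \longrightarrow\ C^\infty(X_0^\bullet(F))$$
is the $G(F)$-equivariant map which is the identity near infinity. When $X$ is a group, it is adjoint to the map responsible for Bernstein's second adjointness \cite{BK}. For spherical varieties it underlies the harmonic analysis of Sakellaridis and Venkatesh \cite{SV}.

\sssec{\textbf{The degeneration}}
A dominant cocharacter $\lambda$ of $G$ filters the coordinate ring of $X$. It therefore defines a degeneration of $X$ to an affine scheme $X_0$ containing a boundary degeneration $X_0^\bullet$. The horospherical degeneration of every $X$ arises in this way. So do all boundary degenerations of wavefront varieties, the class for which the theory of \cite{SV} is developed. Given a smooth projective curve, $G$-bundles with a section of this family form a stack
$$s:\ \CM\ \longrightarrow\ \BA^1.$$
When $X$ is a group, $\CM$ is a one-parameter subfamily of the Drinfeld-Lafforgue-Vinberg degeneration $\VinBun$.

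\sssec{\textbf{The problem}}
Bezrukavnikov and Kazhdan asked whether the asymptotics map of a group comes from a nearby cycles functor. Sakellaridis conjectured that, for spherical varieties, it is computed by the nearby cycles $\Psi$ of the family $\CM$. We follow the account of both questions in \cite[Sec.~1.5]{Sch1}. Concretely, let $\CF$ be a complex on the general fiber of $\CM$ which is built from local data, and whose trace function is a product $\prod_v f_v$ over the points of the curve. One wants the identity
\begin{equation}\label{main identity}
\tr\Psi(\CF)\ =\ \prod_v\Asymp(f_v).
\end{equation}
Schieder \cite{Sch1} obtained it for the IC-sheaf when $X=\SL_2$, and left open the categorification of the full asymptotics map.

\ssec{Main results}

Throughout we impose the assumptions of Subsection \ref{assumptions}. They hold for groups in every characteristic, and for any given spherical variety in large characteristic.

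\sssec{\textbf{The conjecture of Sakellaridis}}
Theorem \ref{unramified theorem} proves \eqref{main identity} for the IC-sheaf. There is no restriction on the singularities of $X$, on its dual group, or on the generic stabilizers of a Borel subgroup, and $X_0$ need not be horospherical.

\sssec{\textbf{Ramified sheaves}}
With level structure the identity \eqref{main identity} is false in general. Already for $\SL_2$, two complexes with the same trace function can have nearby cycles with different trace functions (Proposition \ref{counterexample}). One must therefore find the right class of complexes.

Theorem \ref{ramified theorem} proves \eqref{main identity} for a class which we call \emph{admissible}. It contains all Iwahori-equivariant complexes. It also contains the isotypic components of complexes adapted to any Bushnell-Kutzko cover of a supercuspidal type, of any depth.

\sssec{\textbf{The full asymptotics map}}
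Theorem \ref{exhaustion theorem} shows that this class is large enough. If $p$ does not divide the order of the Weyl group, then every function in $C_c^\infty(X(F))$ is the trace function of an admissible linear combination of complexes. Thus nearby cycles compute the asymptotics map on every Bernstein block.

\sssec{\textbf{What is not covered}}
If $X$ is not wavefront, some of its boundary degenerations need not come from a dominant cocharacter, and we do not treat those. Our theorems concern traces of Frobenius; we do not describe the monodromy filtration on $\Psi$.

\ssec{Relation to earlier work}

Schieder extended his result on the IC-sheaf to all reductive groups in \cite{Sch2}. L.~Chen \cite{Ch} related the nearby cycles of the group case to the long intertwining functor on the affine Grassmannian and the affine flag variety. A finite-dimensional analog for character sheaves is due to Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}.

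The closest earlier work is that of Sakellaridis and Wang \cite{SW}. They consider unramified sheaves and the horospherical degeneration, for varieties on whose open Borel orbit the Borel subgroup acts freely. In that setting they prove that nearby cycles commute with the Radon transform, and they compute the nearby cycles of the IC-sheaf in the Grothendieck group when the dual group of $X$ is that of $G$. We know of no earlier result at positive depth, even for groups.

\ssec{Proofs via local models}

The cocharacter $\lambda$ defines a parabolic subgroup $P=LU$, and the asymptotics map is characterized by preserving integrals over generic $U$-orbits and their translates \cite{BK}, \cite{SV}, \cite{W}. We realize these orbits as the fibers of a parabolic Zastava space with level structure. The proof then has three steps.

First, a deformation argument modeled on \cite{BNS} shows that the stalks of $\Psi$ depend only on local data, and can be computed on the Zastava space. Second, the contraction principle, used as in \cite{Sch1} and \cite{SW}, shows that $\Psi$ preserves the integrals over $U$-orbits. With level structure this requires the complex to be monodromic for $\lambda$, so it controls only finitely many of the translates one needs. Third, we show that for vectors which are isotypic for a cover, these finitely many translates determine all the others. For principal series types this is related to the description of relevant orbits in \cite{KS}.

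\ssec{Structure of the article}

In Section \ref{degeneration} we define the degeneration, and in Section \ref{statements} we state the main theorems. Section \ref{asymptotics} constructs the asymptotics map in our setting, since \cite{SV} works in characteristic $0$. Section \ref{local models} introduces the local models. In Section \ref{nearby cycles} we prove \eqref{main identity}, and in Section \ref{existence} we construct admissible complexes for all Bernstein blocks.

\ssec{Notation and conventions}

Let $\kk=\mathbb F_q$. We fix $T\subset B\subset G$ and denote the Weyl group by $W$; its elements are represented in $G(\kk)$. Groups act on varieties on the right, and on functions by $(gf)(x)=f(xg)$. A function is \emph{smooth} if an open subgroup fixes it. Complexes are bounded constructible Weil complexes over $\Ql\cong\mathbb C$, and $\tr$ denotes the trace of geometric Frobenius on stalks. As in \cite{BNS}, the IC-sheaf is the direct sum over the irreducible components of their IC-sheaves, each normalized to be generically $\Ql$ in degree $0$. It commutes with smooth pullback.

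Let $C$ be a smooth projective geometrically connected curve over $\kk$, with function field $\BK$, adeles $\bA$, and completions $F_v\supset O_v$. When $v$ is fixed we write $F\supset O$, and $t$ for a uniformizer. A set of $F$-points of a quasi-affine scheme is \emph{bounded} if all regular functions are bounded on it.

\section{The degeneration}\label{degeneration}

\ssec{The degeneration of $X$}

\sssec{Definition}
Fix a geometrically integral affine $G$-variety $X$ and a dominant cocharacter $\lambda:\Gm\to T$. Let $P=LU$ and $P^-=LU^-$ be the opposite parabolic subgroups defined by $\lambda$, with $B\subset P$. Let $\kk[X]_{\leq n}$ be the largest $G$-submodule of $\kk[X]$ on which all weights of $\lambda$ are $\leq n$. Following Popov and Grosshans (see \cite{Gr}), we set
$$\CX\ =\ \Spec\ \bigoplus_{n\in\mathbb Z}\ \kk[X]_{\leq n}\,s^n.$$
For $X=G$ this is a one-parameter subfamily of the Vinberg semigroup. In general $\kk[\CX]$ is the ring of $G$-invariant functions on the product of $X$ with that subfamily, so $\CX$ is of finite type.

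The grading defines a $\Gm$-action $y\mapsto a\cdot y$ which commutes with $G$ and identifies $\CX|_{s\neq0}$ with $X\times\Gm$. The fiber over $s=1$ is $X$. We denote the fiber over $s=0$ by $X_0$.

\sssec{The contracting action}
Define a second action by $a\star y=(a\cdot y)\lambda(a)^{-1}$. If $f\in\kk[X]_{\leq n}$ has $\lambda$-weight $m$, then $fs^n$ has $\star$-weight $n-m\geq0$. Hence $\star$ extends to an action of the multiplicative monoid $\BA^1$. The weight is $0$ exactly when $f$ is $U$-invariant of weight $n$. Setting $\Zb=\Spec\kk[X]^U$, we obtain $L$-equivariant maps
$$\pi:\ \CX\longrightarrow\Zb,\qquad \iota:\ \Zb\hookrightarrow X_0,\qquad 0\star y=\iota\pi(y).$$
The map $\pi$ is $U$-invariant, and $\kk[\CX]^U=\kk[\Zb][s]$. Since $U^-$ lowers $\lambda$-weights, it fixes $\iota(\Zb)$ pointwise.

\sssec{Assumptions}\label{assumptions}
We assume the following.
\begin{itemize}
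\item[(A1)] There is a $B$-eigenfunction $\delta\in\kk[X]$ whose weight $\chi$ is positive on each simple coroot not belonging to $L$.
\item[(A2)] $\Zb$ has an open $L$-orbit $Z$ with smooth stabilizers, and $\CX^\circ=\pi^{-1}(Z)$ is a $U$-torsor over $Z\times\BA^1$.
\end{itemize}

\begin{lemma}\label{examples}
The assumptions hold in the following cases.
\begin{itemize}
\item[(a)] $X$ is a split reductive group, $G=X\times X$, and $\lambda=(-\mu,\mu)$.
\item[(b)] $X$ has an open $B$-orbit with smooth stabilizers, and there is a $\delta$ as in \textup{(A1)} such that $p$ divides none of the nonzero pairings of $\chi$ with coroots.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a), let $\delta$ be the highest matrix coefficient of a Weyl module of regular highest weight. In both cases regard $\delta$ as a function on $\Zb$, and hence on $\CX$. Let $P_\delta$ be the parabolic subgroup defined by $\chi$, and $U_\delta\supset U$ its unipotent radical. We claim that there is a $U_\delta$-equivariant map $\CX_\delta\to U_\delta$, where $\CX_\delta=\{\delta\neq0\}$.

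In case (a), $X_\delta$ is the big cell. Its unipotent coordinates are quotients of matrix coefficients of a Weyl module by the highest one, which we may take to be a power of $\delta$. They therefore extend to $\CX_\delta$. In case (b) we use Knop's argument \cite{Kn}. The map
$$y\ \longmapsto\ \bigl(\xi\mapsto(\xi\delta)(y)/\delta(y)\bigr)$$
sends $\CX_\delta$ equivariantly to the affine space of linear forms on $\operatorname{Lie}G$ which restrict to $d\chi$ on $\operatorname{Lie}P_\delta$. By the condition on $p$, the group $U_\delta$ acts simply transitively on this space.

It follows that $\CX_\delta$ is a $U$-torsor over $\Spec\kk[\CX_\delta]^U=\Zb_\delta\times\BA^1$. The open $B$-orbit of $X$ maps into an open $L$-orbit $Z$ with smooth stabilizers. The $L$-translates of $\Zb_\delta$ cover $Z$, which gives (A2).
\end{proof}

\sssec{Remark}
Let $X$ be an affine spherical variety in characteristic $0$, and take $\chi$ in the interior of its weight monoid. Summing a dominant cocharacter over the stabilizer of $\chi$ in $W$ only rescales the filtration, and achieves (A1). After spreading out, case (b) applies to the reductions at all closed points of a dense open subset of the base.

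\sssec{The open orbits}
Let $\CX^\bullet=\CX^\circ G$. We write $X^\circ\subset X^\bullet$ and $X_0^\circ\subset X_0^\bullet$ for the fibers over $1$ and $0$. By (A2), both $\CX^\circ$ and $\CX^\bullet$ are smooth over $\BA^1$, and the action maps
\begin{equation}\label{action maps}
\CX^\circ\times P\to\CX^\circ\times_{\BA^1}\CX^\circ,\qquad \CX^\bullet\times G\to\CX^\bullet\times_{\BA^1}\CX^\bullet
\end{equation}
are smooth. Moreover
$$X_0^\bullet\ =\ Z\times^{P^-}G.$$
Indeed, the map $(z,g)\mapsto\iota(z)g$ identifies the open subset $Z\times U$ with $X_0^\circ$. By homogeneity it is \'etale and surjective, and being birational it is an isomorphism.

\ssec{The global model}

\sssec{Definition}
Choose a $G\times\Gm$-equivariant closed embedding $\CX\subset V\times\BA^1$, where $V^*$ is a finite-dimensional graded $G$-submodule of $\kk[\CX]$. The action $\star$ of $\BA^1$ extends to $V$. Fix a finite set of places $S$, also regarded as a reduced divisor, and integers $r\geq0$ and $n\geq2r$.

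A point of $\CM$ with values in a $\kk$-algebra $R$ consists of
\begin{itemize}
\item a $G$-bundle on $C_R$, trivialized over the divisor $nS$;
\item a section $\sigma$ of the associated bundle with fiber $V$, with poles bounded by $rS$;
\item an element $s\in R$.
\end{itemize}
We require that $(\sigma,s)$ lie in $\CX$ away from $S$, and in $\CX^\bullet$ at the generic point of every geometric fiber of $C_R$. This is an algebraic stack, locally of finite type. Let $\CM_0$ and $\CM_1$ be its fibers over $s=0$ and $s=1$.

For example, let $X=\SL_2$, let $\mu$ be the positive coroot, and let $S=\emptyset$. Then $\CX$ is the space of pairs $(m,s)$ with $m$ a $2\times2$ matrix and $\det m=s^4$. Thus $\CM$ is the base change of the family of \cite{Sch1} along $s\mapsto s^4$.

\sssec{Jets and rational points}
Regard $J_{v,r}=t^{-r}V(O_v)/t^rV(O_v)$ as an affine space over $\kk$, and put $J=\prod_{v\in S}J_{v,r}$. Expanding $\sigma$ in the given trivialization defines a map $\ev:\CM\to J$.

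Let $K_v\subset G(O_v)$ be the $n$-th congruence subgroup for $v\in S$, and let $K_v=G(O_v)$ otherwise. By Weil uniformization, the $\kk$-points of $\CM_0$ are the pairs
$$(y,g)\ \in\ X_0^\bullet(\BK)\times^{G(\BK)}G(\bA)\Big/\prod_vK_v$$
such that $yg_v\in t^{-r}V(O_v)$ for $v\in S$ and $yg_v\in V(O_v)$ for $v\notin S$. We regard trace functions on $\CM_0$ as functions of $(y,g)$, extended by zero to all pairs. The same applies to $\CM_1$, with $X^\bullet$ in place of $X_0^\bullet$.

\section{Statement of main theorems}\label{statements}

\ssec{Preliminaries about nearby cycles}

Let $s$ be a function on a stack, and let $i$ and $j$ be the inclusions of its zero locus and of the complement. We denote by $\Psi$ the tame nearby cycles functor, without shift or twist. Frobenius acts through its lift which fixes a compatible system of roots of $s$. Let $\CE$ be the pushforward of $\Ql$ along the $(q-1)$-st power map of $\Gm$.

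\begin{lemma}\label{trace lemma}
We have $\tr\,i^*j_*(\CF\otimes s^*\CE)=(1-q)\tr\Psi(\CF)$.
\end{lemma}

\begin{proof}
Decompose a stalk of $\Psi(\CF)$ into generalized eigenspaces for tame inertia. Frobenius permutes the eigenvalues through the $q$-th power map. So only the sum $\Psi'$ of the eigenspaces whose eigenvalue has order dividing $q-1$ contributes to the trace. The stalk on the left is the cohomology of the subgroup of index $q-1$ of tame inertia with coefficients in $\Psi(\CF)$. It is computed by the two-term complex $\Psi'\to\Psi'(-1)$.
\end{proof}

\ssec{The asymptotics map}

Fix a place. Let $\CC(X)$ be the space of smooth functions on $X^\bullet(F)$ whose support is bounded in $X(F)$, and define $\CC(X_0)$ in the same way. For $f$ in either space, define the \emph{Radon transform}
$$\Rad f(z,g)=\int_{U(F)}f(xug)\,du,\qquad z\in Z(F),\ g\in G(F).$$
Here $x$ is any $F$-point of $X^\circ$, respectively $X_0^\circ$, over $z$, and $U(O)$ has volume $1$. The integrand has compact support, because $u\mapsto xu$ is an isomorphism onto a fiber of $\pi$. Put $\tau=\lambda(t)^{-1}$.

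\begin{proposition}\label{asymptotics proposition}
\mbox{}
\begin{itemize}
\item[(a)] For each $f\in\CC(X)$ there is a unique $\Asymp(f)\in\CC(X_0)$ with the same Radon transform as $f$.
\item[(b)] $\Asymp$ is the unique $G(F)$-equivariant map $\CC(X)\to\CC(X_0)$ with the following property. For each $x\in X^\circ(F)$ and each compact open subgroup $K$ there is an $e_0$ such that
$$\Asymp(f)(\iota\pi(x)\tau^e)=f(x\tau^e)$$
for all $e\geq e_0$ and all $K$-invariant $f$.
\end{itemize}
\end{proposition}

Part (b) is the agreement near infinity by which the map is defined in \cite{BK} and \cite{SV}. The proof is given in Section \ref{asymptotics}.

\ssec{Nearby cycles of the IC-sheaf}

Let $\Phi_v\in\CC(X)$ be the IC-function of the arc space of $X$ at $v$, as defined in \cite{BNS}. Its value at an arc is the trace of Frobenius on the IC-stalk of a finite-dimensional formal model of the arc space. It is $G(O_v)$-invariant, is supported on $X(O_v)$, and equals $1$ on $X^\bullet(O_v)$.

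\begin{theorem}\label{unramified theorem}
Let $S=\emptyset$, and let $\CF$ be the IC-sheaf of $\CM|_{s\neq0}$. Then for every $(y,g)\in\CM_0(\kk)$ we have
$$\tr\Psi(\CF)(y,g)\ =\ \prod_v\Asymp(\Phi_v)(yg_v).$$
\end{theorem}

\ssec{Nearby cycles of ramified sheaves}

\sssec{Complexes on the loop space}
A complex on $J_{v,r}$ determines one on $J_{v,r+1}$, by pullback and extension by zero. We call the objects of the resulting colimit \emph{complexes on the loop space}. Let $\KK_v$ be their Grothendieck group, tensored with $\Ql$. The group $G(F_v)$ acts smoothly on $\KK_v$ by translation, and taking traces gives an equivariant map
$$\tr:\ \KK_v\ \longrightarrow\ C_c^\infty(X(F_v)).$$

Given such complexes $\CG=(\CG_v)_{v\in S}$, let $\CF_\CG$ be the pullback of $\boxtimes_v\,\CG_v$ along the map $s^{-1}\cdot\ev:\CM|_{s\neq0}\to J$. Its trace function on $\CM_1$ is $(x,g)\mapsto\prod_vf_v(xg_v)$, where
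$$f_v=\tr\CG_v\ \ \text{for } v\in S,\qquad f_v=\mathbf 1_{X(O_v)}\ \ \text{for } v\notin S.$$
Put $\phi_\CG=\tr\Psi(\CF_\CG)$. This function does not depend on $r$ and $n$, since $\Psi$ commutes with closed pushforward and smooth pullback. It extends multilinearly to $\CG_v\in\KK_v$. For $\gamma\in\prod_{v\in S}G(F_v)$ we have
\begin{equation}\label{equivariance}
\phi_{\gamma\CG}(y,g)=\phi_\CG(y,g\gamma).
\end{equation}
Indeed, regluing by $\gamma$ is a smooth map from bundles of sufficiently high level to bundles of level $n$, and it does not change them away from $S$.

\sssec{Covers}
Let $Q=MN$ be a standard parabolic subgroup, and let $A\subset T$ be the connected center of $M$. By a \emph{cover} we mean a $G$-cover $(K,\rho)$, in the sense of \cite{BuK}, of a type $(K_M,\rho_M)$ for finitely many supercuspidal components of $M(F)$. We use the following properties \cite[7.9, 8.1, 8.5]{BuK}.
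\begin{itemize}
\item[(C1)] $K=K_MK_NK_{N^-}$, where subscripts denote intersections. The irreducible representation $\rho$ is trivial on $K_N$ and $K_{N^-}$, and restricts to $\rho_M$.
\item[(C2)] For every smooth representation $\Pi$, the projection to the Jacquet module induces an isomorphism of isotypic parts $\Pi^\rho\to(\Pi_N)^{\rho_M}$.
\item[(C3)] If $L'\supset M$ is a Levi subgroup, then $(K\cap L',\rho)$ is an $L'$-cover of $(K_M,\rho_M)$, and $(K,\rho)$ is a $G$-cover of $(K\cap L',\rho)$.
\end{itemize}
We denote by $e_\rho$ the projector onto the $\rho$-isotypic part.

\sssec{Admissible complexes}\label{admissible}
A complex on the loop space is \emph{monodromic} for a torus $A\to T$ if, for some $m\geq1$, its pullbacks along $(a,y)\mapsto ya^m$ and $(a,y)\mapsto y$ are isomorphic over $\bar\kk$. Consider the following elements of $\KK_v$:
\begin{itemize}
\item[(a)] complexes which are $T$-monodromic and are isomorphic to their translates by the pro-$p$ Iwahori subgroup $I^+$;
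\item[(b)] the elements $e_\rho\CG$, where $(K,\rho)$ is a cover and $\CG$ is \emph{adapted} to it. By this we mean that $\CG$ is $A$-monodromic and is isomorphic to its translates by $K_N$ and $K_{N^-}$.
\end{itemize}
An element of $\KK_v$ is \emph{admissible} if it is a linear combination of $G(F_v)$-translates of these. All Iwahori-equivariant complexes are of type (a).

\begin{theorem}\label{ramified theorem}
If $\CG_v\in\KK_v$ is admissible for each $v\in S$, then
$$\phi_\CG(y,g)\ =\ \prod_v\Asymp(f_v)(yg_v)$$
for all $y\in X_0^\bullet(\BK)$ and $g\in G(\bA)$.
\end{theorem}

\begin{theorem}\label{exhaustion theorem}
Assume that $p$ does not divide $|W|$. Then every function in $C_c^\infty(X(F_v))$ is the trace function of an admissible element of $\KK_v$.
\end{theorem}

\sssec{Remark}
Suppose that $\rho$ is a character, and that translating an adapted complex $\CG$ by $\gamma\in K$ multiplies its Frobenius structure by $\rho(\gamma)$. Then $e_\rho$ changes neither side of the identity, so Theorem \ref{ramified theorem} holds for $\CG$ itself. This is the situation for complexes equivariant against the multiplicative local system of a principal series type, as in \cite{KS}.

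\ssec{A counterexample}

Some hypothesis on $\CG$ is necessary in Theorem \ref{ramified theorem}.

\begin{proposition}\label{counterexample}
Let $X=\SL_2$, and let $S$ consist of one rational point $v$. There are complexes $\CG,\CG'$ on $V(O)/tV(O)$ with $\tr\CG=\tr\CG'$ and $\phi_\CG\neq\phi_{\CG'}$.
\end{proposition}

\begin{proof}
Here $V$ is the space of $2\times2$ matrices. Let $\CG$ be the constant sheaf, and let $\CG'$ be the sum of the skyscraper sheaves at all $\kk$-points. Consider the point of $\CM_0$ given by the trivial bundle and a constant matrix of rank $1$. The substack where $\sigma$ has no poles is smooth over $\BA^1$ at this point \cite[Sec.~2.2]{Sch1}, so $\phi_\CG=1$ there. On the support of $\CF_{\CG'}$ we have $\sigma(v)=s^2m$ for one of finitely many matrices $m$. Hence $\Psi(\CF_{\CG'})$ is supported where $\sigma(v)=0$, and $\phi_{\CG'}=0$ at our point.
\end{proof}

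\section{Construction of the asymptotics map}\label{asymptotics}

We deduce Proposition \ref{asymptotics proposition} from the case of a group, inverting the intertwining operator by the kernel used in \cite{BK} and \cite{W}. Until Subsection \ref{adelic} we fix a place and write $G$, $L$, $U$ for the groups of $F$-points.

\ssec{The case of a group}

Let $\mathbb X=G/U\times^LU^-\backslash G$, with base point $o$. Thus $uo=o=ou^-$ and $lo=ol$. We use the existence of a $G\times G$-equivariant map $\As:C_c^\infty(G)\to C^\infty(\mathbb X)$ with the following properties.
\begin{itemize}
\item[(B1)] For each compact open $K$ there is an $e_0$ such that $\As\varphi(o\tau^e)=\varphi(\tau^e)$ for all $e\geq e_0$ and all $K$-bi-invariant $\varphi$.
\item[(B2)] Each function $\As\varphi$ has bounded support.
\end{itemize}
The map $\As$ is the adjoint of the Bernstein map of \cite[Sec.~5]{BK}, and (B1) is its defining property. Property (B2) is \cite[Prop.~7.1]{BK} for $P=B$. For general $P$ see \cite[Sec.~2.7]{W}, and compare \cite[Sec.~5.4]{SV}.

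These properties imply
\begin{equation}\label{group Radon}
\int_U\As\varphi(ou)\,du=\int_U\varphi(u)\,du,\qquad \int_{U^-}\As\varphi(uo)\,du=\int_{U^-}\varphi(u)\,du.
\end{equation}
Indeed, let $\varphi$ be bi-invariant under a principal congruence subgroup $K$, and apply (B1) to $g\mapsto\int_K\varphi(gk\tau^{-e})\,dk$. By the Iwahori decomposition, this gives the first identity with $U$ replaced by $\tau^eK_U\tau^{-e}$. These subgroups exhaust $U$. The second identity is symmetric.

\ssec{Inverting the intertwining operator}

Fix generators $\omega$ of the monoid of dominant weights. For $c\geq0$, let $L_c$ be the union of the double cosets $L(O)\mu(t)L(O)$, where $\mu$ is $L$-antidominant and $\langle\omega,\mu\rangle\geq-c$ for all generators. Equivalently, $L_c$ consists of the elements of $L$ whose norm on the top $\lambda$-weight space of each of the corresponding Weyl modules is at most $|t|^{-c}$. In particular $L_0$ is a monoid. By (B2), each $\As\varphi$ is supported on $G(O)L_c\,o\,G(O)$ for some $c$.

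\begin{lemma}\label{properness}
Let $\Omega\subset\Zb(F)$ be bounded and let $\Gamma\subset Z(F)$ be compact.
\begin{itemize}
\item[(a)] The set $\Omega L_c$ is bounded, and $\Zb(O)L_0=\Zb(O)$.
\item[(b)] The set of $m\in L_c$ such that $\Gamma m^{-1}$ meets $\Omega$ is relatively compact in $L$. It is contained in $L(O)$ if $c=0$, $\Gamma\subset Z(O)$ and $\Omega=\Zb(O)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\Omega$ and $\Gamma$ are $L(O)$-stable, and consider only elements $m=\mu(t)$ as above.

A weight $\nu$ of $\kk[X]^U$ is non-negative on the coroots of $U$. Hence its $L$-dominant conjugate $\nu^+$ is dominant. Since $\langle\nu,\mu\rangle\geq\langle\nu^+,\mu\rangle$, part (a) follows.

For (b), write $\mu=\mu_0+\sum n_i\check\alpha_i$ with $\mu_0$ bounded and $n_i\geq0$. The $L$-module generated by $\delta$ has no common zero on $Z$, and its weights satisfy $\langle\nu,\mu\rangle\geq\langle\chi,\mu\rangle$. So if $\Gamma\mu(t)^{-1}$ meets $\Omega$, then $\langle\chi,\mu\rangle$ is bounded above. By (A1), this bounds $n_i$ for the simple coroots outside $L$. The inequality $\langle2\rho_L,\mu\rangle\leq0$ then bounds the other $n_i$. In the integral case all of these bounds are $0$.
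\end{proof}

Fix $z\in Z(F)$. Let $\CC_z^-$ be the space of smooth functions on $U^-\backslash G$ supported on $\{lk: zl\in\Omega,\ k\in G(O)\}$ for some bounded $\Omega\subset\Zb(F)$. Define $\CC_z^+$ in the same way for $U\backslash G$. Since $u\mapsto\iota(z)u$ is a closed immersion and $\pi(\iota(z)ul)=zl$, the intertwining operator
$$\II\phi(g)=\int_U\phi(ug)\,du$$
is defined on $\CC_z^-$ and takes values in $\CC_z^+$.

\begin{lemma}\label{inversion}
The operator $\II:\CC_z^-\to\CC_z^+$ is bijective. On $K$-invariant functions its inverse is
\begin{equation}\label{inverse}
\psi\ \longmapsto\ \Bigl(g\mapsto\int_{G/U}\psi(h^{-1})\,\Xi(hog)\,dh\Bigr),
\end{equation}
where $\Xi=\As(e_K)$ and $e_K=\mathbf 1_K/\operatorname{vol}(K)$.
\end{lemma}

\begin{proof}
Suppose that the integrand is nonzero. Then $g\in U^-lG(O)$ and $h\in G(O)ml^{-1}U$ for some $l\in L$ and $m\in L_c$ with $zlm^{-1}\in\Omega$. By Lemma \ref{properness}(b), $h$ stays in a compact subset of $G/U$ when $g$ stays in a compact set. Since $zl\in\Omega L_c$, Lemma \ref{properness}(a) shows that \eqref{inverse} takes values in $\CC_z^-$. The same bounds show that all integrands below have compact support.

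By the first identity in \eqref{group Radon}, applying $\II$ to \eqref{inverse} gives
$$\int_{G/U}\psi(h^{-1})\int_Ue_K(hug)\,du\,dh=\psi(g).$$
By the second, applying \eqref{inverse} to $\II\phi$ gives
$$\int_G\phi(h^{-1})\,\Xi(hog)\,dh=\int_{G/U^-}\phi(h^{-1})\int_{U^-}e_K(hug)\,du\,dh=\phi(g).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{asymptotics proposition}]
The function $\Rad f(z,\cdot)$ lies in $\CC_z^+$. We define $g\mapsto\Asymp(f)(\iota(z)g)$ to be its preimage under $\II$. By injectivity of $\II$, these functions are compatible as $z$ varies, and the resulting map is equivariant. The support bound $\Omega L_c$ does not depend on $z$. This proves (a). If $f$ is $K$-invariant, then \eqref{inverse} reads
\begin{equation}\label{kernel formula}
\Asymp(f)(\iota\pi(x)g)=\int_Gf(xh^{-1})\,\Xi(hog)\,dh.
\end{equation}

For (b) we may shrink $K$. By (A2), the orbit of $x$ under any open subgroup of $P$ is open. Let $K$ be the product of a principal congruence subgroup of $P$ with a much smaller one of $G$. Then $K$ has an Iwahori decomposition, and $xK=x(K\cap P)$. For $g=\tau^e$ with $e\geq0$, both $f(xg)$ and the left side of \eqref{kernel formula} are therefore unchanged when $x$ is replaced by $xk$ with $k\in K$. Averaging over $K$ gives
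$$\Asymp(f)(\iota\pi(x)\tau^e)=\int_Gf(xh^{-1})\int_K\Xi(hko\tau^e)\,dk\,dh.$$
For $e\geq e_0$, property (B1) lets us replace $\Xi(hko\tau^e)$ by $e_K(hk\tau^e)$ in the inner integral. The result is $f(x\tau^e)$.

Finally, let $D$ be the difference of two maps as in (b). The functional $f\mapsto Df(\iota(z))$ factors through the Jacquet module $\CC(X)_{U^-}$, and it kills $\tau^e\CC(X)^K$ for large $e$. By Bernstein's form of Jacquet's lemma \cite{Be}, the image of $\CC(X)^K$ is the whole $\tau$-stable subspace $(\CC(X)_{U^-})^{K\cap L}$. As $K$ is arbitrarily small, $D=0$.
\end{proof}

\ssec{The adelic intertwining operator}\label{adelic}

\begin{lemma}\label{adelic lemma}
\mbox{}
\begin{itemize}
\item[(a)] Let $f\in\CC(X)$ be $G(O)$-invariant, supported on $X(O)$, and equal to $1$ on $X^\bullet(O)$. Then $\Asymp(f)$ is supported on $X_0(O)$ and equals $1$ on $\iota(Z(O))$.
\item[(b)] Let $z\in Z(\BK)$. Let $\phi$ be a function on $U^-(\bA)\backslash G(\bA)/\prod_vK_v$, on whose support $\iota(z)g_v$ is bounded for $v\in S$ and integral for $v\notin S$. If $\int_{U(\bA)}\phi(ug)\,du=0$ for all $g$, then $\phi=0$.
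\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta$ be the modulus of the action of $L$ on $U$. For $u\in U(F)$, write $u\in U^-(F)\,m(u)^{-1}G(O)$. Evaluating on top weight spaces shows that $m(u)\in L_0$, and that $\Delta(m(u))\leq q^{-1}$ unless $u\in U(O)$. Regard $G(O)$-invariant functions as functions on $L(F)/L(O)$. Then
$$\II=\Delta\cdot(1+\II_+),\qquad \II_+\phi(l)=\int_{u\notin U(O)}\phi(l\,m(u)^{-1})\,du.$$
By Lemma \ref{properness}(a), the operator $\II_+$ preserves the space of functions supported where $zl$ is integral. The value $\II_+^e\phi(l)$ involves only points $lm^{-1}$ with $m\in L_0$ and $\Delta(m)\leq q^{-e}$. By Lemma \ref{properness}(b), it vanishes for large $e$, and for all $e\geq1$ if $zl\in Z(O)$. Thus $\sum_e(-\II_+)^e$ inverts $1+\II_+$ on this space. Since $\Rad f(z,1)=1$ for $z\in Z(O)$, this proves (a).

The same argument applies to all places outside $S$ at once, because for an adelic $l$ we have $zl_v\in Z(O_v)$ for almost all $v$. So the intertwining operator away from $S$ is injective. The operators at the places of $S$ are injective by Lemma \ref{inversion}, which proves (b).
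\end{proof}

\section{Local models}\label{local models}

\ssec{Definition of the local models}

Define $\CY$ in the same way as $\CM$, with $(P,\CX^\circ)$ in place of $(G,\CX^\bullet)$. This is a parabolic Zastava space (compare \cite{BFGM}, \cite{SW}) with poles and level structure. It maps to $\CM$ by induction of bundles.

Let $\CZ$ be the analogous stack of $L$-bundles with level structure and with a section of $\iota(\Zb)\subset V$ which lies generically in $\iota(Z)$. The maps $\pi$ and $\iota$ induce a projection and a section
$$\pi:\ \CY\longrightarrow\CZ,\qquad\iota:\ \CZ\longrightarrow\CY|_{s=0}.$$

From now on $\CF$ denotes either the IC-sheaf or the complex $\CF_\CG$. Both are defined on the locus $s\neq0$ of any stack over $J\times\BA^1$, and both are compatible with smooth maps over $J\times\BA^1$.

\ssec{Comparison with the global model}

The map $\CY\to\CM$ is not smooth in general, so we compare the two stacks through their loops. A $\kk$-point of either has a \emph{local component} in $\CX(F_v)/K_v$ at each place $v$.

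\begin{proposition}\label{locality}
Let each of $\CN_1,\CN_2$ be either $\CM$ or $\CY$. Let $m_i\in\CN_i(\kk)$ be points with the same local components. If $s=1$ at these points, then $\tr\CF$ takes the same value at both. If $s=0$, then $\tr\Psi(\CF)$ does.
\end{proposition}

\begin{proof}
Choose a nonempty finite set of places $S'\supset S$, outside of which the section of $m_i$ lies in $\CX^\bullet$ if $\CN_i=\CM$, and in $\CX^\circ$ if $\CN_i=\CY$. Trivialize the bundles on the formal discs at $v\in S'$, compatibly with the level structures, so that both points give the same loops $\gamma_v$.

For an Artin local $\kk$-algebra $R$ with residue field $\kk$, let $\Def(R)$ be the following groupoid. An object consists of a deformation $s\in R$ of the given value of $s$, and of deformations of the $\gamma_v$ in $\CX(R\otimes F_v)$ which lie over $s$ and satisfy the bounds on poles. Morphisms come from the formal completion $\widehat K$ of the pro-algebraic group $\prod_{v\in S'}K_v$. Restriction to formal discs maps the deformations of $m_i$ to $\Def$, over $J\times\BA^1$.

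We claim that this map is formally smooth. Let $R'\to R$ be a small extension. Suppose we are given a deformation of $m_i$ over $R$, and a lift of its image to $\Def(R')$. Since $\widehat K$ is formally smooth, we may assume that the loops themselves are lifted. On the affine curve $C\smallsetminus S'$, the deformation is a map to $[\CX^\bullet/G]$ or to $[\CX^\circ/P]$. This stack is smooth over $\BA^1$, so the map lifts to $R'$ with the prescribed $s$. By \eqref{action maps} its diagonal over $\BA^1$ is smooth as well. Hence on each punctured disc this lift is isomorphic to the given loop, by an isomorphism lifting the one over $R$. Formal gluing now gives the required deformation over $R'$.

Choose smooth charts $(Y_i,y_i)\to(\CN_i,m_i)$ with $y_i\in Y_i(\kk)$. By the claim, their completions $\widehat Y_i$ are both versal for $\Def$. Any versal object is obtained from the minimal one by adjoining formal variables \cite[Tag 06T5]{St}. After multiplying the $Y_i$ by affine spaces, we may therefore assume that $\widehat Y_1\cong\widehat Y_2$ over $J\times\BA^1$. By Artin approximation \cite[Cor.~2.6]{Ar}, the $(Y_i,y_i)$ have a common pointed \'etale neighborhood over $J\times\BA^1$. The assertion follows by smooth base change.
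\end{proof}

\begin{lemma}\label{IC product}
For $S=\emptyset$, the trace function of the IC-sheaf of $\CM_1$ is $(x,g)\mapsto\prod_v\Phi_v(xg_v)$.
\end{lemma}

\begin{proof}
We argue as in \cite[Secs.~1--2]{BNS}, keeping the notation above and fixing $s=1$. The product of the formal neighborhoods of the arcs $\gamma_v$ has the form $\widehat Y\times\mathbb D^\infty$. Here $\mathbb D$ is the formal disc, and $Y$ is the product of the Weil restrictions to $\kk$ of finite-dimensional models. The claim above shows that $\widehat Y_1\times\widehat K\to\widehat Y$ is formally smooth. It stays so when $\widehat K\cong\mathbb D^\infty$ is replaced by a finite-dimensional factor for which the tangent map is still surjective. So $Y_1$ and $Y$ have the same IC-stalk, and the K\"unneth formula finishes the proof.
\end{proof}

\ssec{The contraction}

The automorphisms $c_a:h\mapsto\lambda(a)h\lambda(a)^{-1}$ of $P$ extend to an action of the monoid $\BA^1$, with $c_0$ the projection onto $L$. On $V$ we have $a\star(yh)=(a\star y)\,c_a(h)$. We obtain an action $\theta$ of $\BA^1$ on $\CY$ over $\CZ$, by inducing the bundle and its level structure along $c_a$ and applying $a\,\star$ to $(\sigma,s)$. By construction,
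\begin{equation}\label{theta}
\theta_0=\iota\circ\pi,\qquad s\circ\theta_a=as,\qquad \ev\circ\,\theta_a=a\star\ev.
\end{equation}

\begin{lemma}\label{affine}
The map $\pi:\CY\to\CZ$ is affine and of finite type.
\end{lemma}

\begin{proof}
It is of finite type because $\Bun_P\to\Bun_L$ is. Consider a family of points of $\CY$. On the open set where $\sigma$ lies in $\CX^\circ$, assumption (A2) recovers the $P$-bundle and $\sigma$, up to unique isomorphism, from $s$ and the image in $\CZ$. This open set is dense in every fiber. Hence there are no automorphisms over $\CZ$, and $\pi$ is representable by algebraic spaces. For the same reason, an isomorphism over the generic point of a discrete valuation ring $R$ extends outside a subset of codimension $2$ of $C_R$, and hence everywhere. So $\pi$ is separated.

After base change to an affine chart of $\CZ$, we thus have a separated algebraic space of finite type with an $\BA^1$-action. It is its own attractor, and its fixed locus is the section $\iota$. The projection from an attractor to the fixed locus is affine by \cite[Thm.~1.4.2]{Dr}.
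\end{proof}

\begin{lemma}\label{vanishing}
Let $\CF$ be the IC-sheaf, or let $\CF=\CF_\CG$ with each $\CG_v$ monodromic for $\lambda$. Then on $\CZ$ we have $\pi_!\,j_*(\CF\otimes s^*\CE)=0$.
\end{lemma}

\begin{proof}
By \eqref{theta}, the map $s^{-1}\cdot\ev$ intertwines $\theta_a$ with translation by $\lambda(a)^{-1}$. So in both cases $\CF\otimes s^*\CE$ is weakly equivariant over $\bar\kk$ for the action $a\mapsto\theta_{a^m}$, where $m$ is sufficiently divisible. The same then holds for its image under $j_*$. By Lemma \ref{affine}, smooth-locally on $\CZ$ the space $\CY$ is a closed cone in a vector bundle with positive weights. The contraction principle \cite[Sec.~3]{Br} states that $\pi_!\cong\iota^!$ on weakly equivariant complexes. Finally $\iota^!j_*=0$, because $\iota$ lands in the locus $s=0$.
\end{proof}

\section{Nearby cycles}\label{nearby cycles}

\ssec{Reduction to a Radon transform}

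Let $\phi$ be the trace function of $\Psi(\CF)$ on $\CM_0$. Let $f=\prod_vf_v$ be the trace function of $\CF$ on $\CM_1$; for the IC-sheaf we have $f_v=\Phi_v$ by Lemma \ref{IC product}. Fix $z\in Z(\BK)$ and a point $x\in X^\circ(\BK)$ over it, and set
$$d(g)\ =\ \int_{U(\bA)}\bigl(\phi(\iota(z),ug)-f(x,ug)\bigr)\,du,\qquad g\in G(\bA).$$

\begin{lemma}\label{reduction}
If $d=0$ for every $z$, then \eqref{main identity} holds.
\end{lemma}

\begin{proof}
Every point of $X_0^\bullet(\BK)$ is a $G(\BK)$-translate of some $\iota(z)$. Consider the function
$$g\ \longmapsto\ \phi(\iota(z),g)-\prod_v\Asymp(f_v)(\iota(z)g_v).$$
For $u\in U^-(\bA)$, the points $(\iota(z),g)$ and $(\iota(z),ug)$ have the same local components. So this function is left $U^-(\bA)$-invariant, by Proposition \ref{locality}. By Lemma \ref{adelic lemma}(a), almost all factors of the product are $1$, and the support condition of Lemma \ref{adelic lemma}(b) holds. By the definition of $\Asymp$, the integral of the function over $U(\bA)$ is $d$. Now apply Lemma \ref{adelic lemma}(b).
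\end{proof}

\begin{proposition}\label{Radon identity}
Let $\CF$ be as in Lemma \ref{vanishing}. Then $d(g)=0$ whenever $g_v\in P(F_v)$ for all $v\in S$.
\end{proposition}

\begin{proof}
By the Iwasawa decomposition we may assume that $g=l\in L(\bA)$. If $zl$ violates the bounds on poles, then both terms of the integrand vanish. Otherwise $(z,l)$ defines a $\kk$-point of $\CZ$. Let $Y$ be the fiber of $\CY$ over it, and let $Y_0$ and $Y_1$ be the loci $s=0$ and $s=1$ in $Y$.

The trace function of $\CE$ is $q-1$ at $1$, and $0$ at the other points of $\kk^\times$. Lemma \ref{vanishing}, the Grothendieck-Lefschetz formula on $Y$, and Lemma \ref{trace lemma} therefore give
$$(1-q)\sum_{Y_0(\kk)}\tr\Psi(\CF)\ +\ (q-1)\sum_{Y_1(\kk)}\tr\CF\ =\ 0.$$
Here $\CF$ and $\Psi(\CF)$ are formed on $\CY$. By Proposition \ref{locality}, their traces are the values of $f$ and $\phi$ at the images in $\CM$.

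The $P$-bundle of a point of $Y_1(\kk)$ has a unique generic trivialization which lifts that of the $L$-bundle and in which $\sigma=x$. Thus $Y_1(\kk)$ is the set of pairs $(x,ul)$ which satisfy the bounds on poles, where $u$ runs over $U(\bA)$ modulo the subgroup $l\bigl(U(\bA)\cap\prod_vK_v\bigr)l^{-1}$. The same holds for $Y_0(\kk)$, with $\iota(z)$ in place of $x$. So the two sums are the two integrals in $d(l)$, divided by the same volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unramified theorem}]
Since $S=\emptyset$, Proposition \ref{Radon identity} gives $d=0$. Now apply Lemma \ref{reduction}.
\end{proof}

\ssec{Supports of isotypic functions}

When $S\neq\emptyset$, Proposition \ref{Radon identity} controls $d$ only on a small set. The next lemma shows that for covers this suffices. In it, all groups are groups of $F$-points. Given a cover with Levi subgroup $M$, call $w\in W$ \emph{relevant} if $M\subset w^{-1}Lw$. In that case $w^{-1}\lambda w$ takes values in the connected center $A$ of $M$.

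\begin{lemma}\label{support lemma}
Let $(K,\rho)$ be a cover. A smooth $\rho$-isotypic function on $U\backslash G$ which vanishes on $Pw$ for all relevant $w$ is zero.
\end{lemma}

\begin{proof}
The smooth functions on $U\backslash G$ form the representation $\Pi$ induced from the representation $\varpi$ of $P$ on the smooth functions on $L$. For relevant $w$, let $\Pi_w\subset\Pi^\rho$ be the subspace of functions supported on $PwK$. By (C1), an isotypic function which vanishes on $Pw$ vanishes on $PwK=PwK_NK_{N^-}$. It therefore suffices to show that the $\Pi_w$ span $\Pi^\rho$. By (C2), it suffices to show that their images span $(\Pi_N)^{\rho_M}$.

Order the double cosets $PwQ$ so that the initial unions $G_1\subset G_2\subset\cdots$ are open. Filter $\Pi$ by the $Q$-submodules of functions supported on the $G_i$. The Jacquet functor is exact, so this filters $\Pi_N$. By the geometric lemma, the graded piece attached to $PwQ$ is parabolically induced from $M\cap w^{-1}Pw$. If $w$ is not relevant, this is a proper parabolic subgroup of $M$. The piece then has no supercuspidal subquotient, and so no $\rho_M$-isotypic vectors.

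Now let $w$ be relevant, with $PwQ=G_i\smallsetminus G_{i-1}$. We show that $\Pi_w$ lies in the $i$-th step of the filtration, and surjects onto the isotypic part of the $i$-th graded piece. Conjugating $P$, we may assume that $w=1$, so that $M\subset L$.

A suitable element of $A$ contracts the orbit $PN^-\subset P\backslash G$ to the base point. As $G_i$ is open and $Q$-stable, it follows that $PK\subset PN^-Q\subset G_i$. In the big cell $PU^-$ one sees that $PN^-\cap PN=P$. Hence $PK\cap PQ=PK_N$.

Up to a modulus character, which is trivial on $K_M$, the graded piece is $\varpi_{N\cap L}$. The map onto it is integration over $(N\cap P)\backslash N$. For $\alpha\in\Hom_{K\cap L}(\rho,\varpi)$ and a vector $\xi$ of $\rho$, the formula
$$hk\ \longmapsto\ \varpi(h)\,\alpha(\rho(k)\xi),\qquad h\in P,\ k\in K,$$
defines an element of $\Pi_w$, by (C3). By the previous paragraph, its image in the graded piece is a positive multiple of the class of $\alpha(\xi)$. By (C3), and (C2) for $L$, these classes span $(\varpi_{N\cap L})^{\rho_M}$.
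\end{proof}

\begin{proof}[Proof of Theorem \ref{ramified theorem}]
The function $d=d_\CG$ is multilinear in $\CG$, and \eqref{equivariance} gives $d_{\gamma\CG}(g)=d_\CG(g\gamma)$. By Lemma \ref{reduction} we must show that $d_\CG=0$. We may assume that each $\CG_v$ is of type (a) or (b) in Subsection \ref{admissible}.

For type (a), put $W_v=W$. For type (b), let $W_v$ be the set of relevant elements. In the latter case (C1) shows that $\CG_v$ is a linear combination of $K_M$-translates of an adapted complex, and these translates are $A$-monodromic. So in both cases, for each $w\in W_v$, the translate $w\CG_v$ is a linear combination of complexes which are monodromic for $\lambda$. Proposition \ref{Radon identity}, applied to these translates, shows that
$$d_\CG(g)=0\qquad\text{whenever } g_v\in P(F_v)W_v\ \text{ for all } v\in S.$$

We remove these conditions one place at a time. As a function of $g_v$, the function $d_\CG$ is left $U(F_v)$-invariant. For type (a) it is right $I^+$-invariant, and $G(F_v)=P(F_v)WI^+$. For type (b) it is $\rho$-isotypic, and Lemma \ref{support lemma} applies. Hence $d_\CG=0$.
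\end{proof}

\section{Admissible complexes for all Bernstein blocks}\label{existence}

We now prove Theorem \ref{exhaustion theorem}. Fix a place. We regard pro-algebraic groups over its residue field as groups over $\kk$, by Weil restriction.

\ssec{Algebraic covers}

Call a cover $(K,\rho)$ \emph{algebraic} if some pro-algebraic parahoric group containing $A$ has a closed subgroup $\mathbf K^1$ of finite codimension which is normalized by $A$ and satisfies
$$K_N,\ K_{N^-}\ \subset\ \mathbf K^1(\kk)\ \subset\ \ker\rho.$$

\begin{lemma}\label{lifting}
If $(K,\rho)$ is algebraic, then every $\rho$-isotypic $f\in C_c^\infty(X(F))$ is the trace function of an admissible element.
\end{lemma}

\begin{proof}
The function $f$ is $\mathbf K^1(\kk)$-invariant. Extend it to an invariant function in $C_c^\infty(V(F))$. The extension comes from a function on $\Lambda/\Lambda'$, for lattices $\Lambda'\subset\Lambda$ stable under the parahoric group. The group $A\ltimes\mathbf K^1$ acts on the affine space $\Lambda/\Lambda'$ through a finite-dimensional quotient of the form $H=A\ltimes H^1$.

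Let $y$ be a $\kk$-point of $\Lambda/\Lambda'$, and let $\eta$ be a character of $A(\kk)$. Pull back the Kummer sheaf of $\eta$ to $H$, and let $\CG_{y,\eta}$ be its $!$-pushforward along $h\mapsto yh$. This complex is $A$-monodromic and is isomorphic to its $\mathbf K^1(\kk)$-translates, so it is adapted to $(K,\rho)$. Its trace function is $\sum_{h\in H(\kk)}\eta(h)\mathbf 1_{yh}$.

We may choose $H^1$ to be the quotient of $\mathbf K^1$ by a connected subgroup, so that $\mathbf K^1(\kk)\to H^1(\kk)$ is surjective by Lang's theorem. Summing the trace functions over $\eta$ then gives a nonzero multiple of the characteristic function of $y\mathbf K^1(\kk)$. Thus $f=\tr\CG$ for a linear combination $\CG$ of adapted complexes, and $f=e_\rho f=\tr(e_\rho\CG)$.
\end{proof}

\ssec{The types of Kim and Yu}

Assume that $p\nmid|W|$. We recall what we need from \cite[Sec.~4]{Yu} and \cite[Secs.~6--7]{KY}. The construction starts from tame twisted Levi subgroups $G^0\subset\cdots\subset G^d=G$, characters $\phi_i$ of $G^i(F)$ of depth at most $r_i$, a point $b$ of the building, and a depth-zero datum. It produces a Levi subgroup $M$ and a cover $(K,\rho)$. After conjugation $M$ is standard. Its connected center $A$ lies in $G^0$, and $A(O)$ fixes $b$. The group $K$ contains
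$$K_+=G^0_{b,0+}\,G^1_{b,\frac{r_0}2+}\cdots G^d_{b,\frac{r_{d-1}}2+}.$$
The embeddings of buildings are chosen generically, so that $K_N$ and $K_{N^-}$ lie in $K_+$.

For each $i$, the group $K_+$ is contained in
$$G^i_{b,0+}\cdot(G^i,G)_{b,(r_i+,\frac{r_i}2+)}.$$
The second factor is normal in this product, and meets the first in $G^i_{b,r_i+}$. This gives a homomorphism $K_+\to G^i_{b,0+}/G^i_{b,r_i+}$. The restriction of $\rho$ to $K_+$ is a multiple of the product of the pullbacks of the $\phi_i$ along these homomorphisms.

\begin{lemma}\label{KY algebraic}
The cover $(K,\rho)$ is algebraic.
\end{lemma}

\begin{proof}
Let $D^i$ be the torus $G^i/G^i_{\mathrm{der}}$. The prime $p$ does not divide the order of $\pi_1(G^i_{\mathrm{der}})$. By \cite[Sec.~3.5]{Ka}, every character of $G^i(F)$ is therefore trivial on $(G^i_{\mathrm{der}})_{b,0+}$, and $G^i_{b,c}/(G^i_{\mathrm{der}})_{b,c}=D^i_c$ for all $c>0$. Hence $\rho$ is trivial on the kernel of the homomorphism
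$$\kappa:\ K_+\ \longrightarrow\ \prod_iD^i_{0+}/D^i_{r_i+}.$$
All groups above come from smooth models over $O$, compatibly with unramified extensions of $F$. So $\ker\kappa$ is the group of $\kk$-points of a closed subgroup $\mathbf K^1$ of finite codimension in the parahoric group of $b$. Since $A\subset G^i$, the map $\kappa$ is invariant under conjugation by $A$, and $A$ normalizes $\mathbf K^1$.

It remains to see that $\kappa$ kills $K_N$ and $K_{N^-}$. Pass to an unramified extension whose residue field $\kk'$ is so large that some $a\in A(\kk')$ lies in the kernel of no root of $N$. Conjugation by $a$ is an automorphism of the pro-$p$ group $K_+\cap N$, of order prime to $p$ and without nontrivial fixed points. So every element of this group has the form $aua^{-1}u^{-1}$, and is killed by $\kappa$. The same applies to $N^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exhaustion theorem}]
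The trace functions of admissible elements form a $G(F)$-submodule of $C_c^\infty(X(F))$. By Lemmas \ref{lifting} and \ref{KY algebraic}, the quotient contains no Kim-Yu type. But for $p\nmid|W|$ every irreducible smooth representation of $G(F)$ contains one, by Fintzen's theorem \cite[Thm.~7.12]{Fi}. So the quotient has no irreducible subquotient, and is zero.
\end{proof}

\begin{thebibliography}{BFGM}

\bibitem[Ar]{Ar} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Be]{Be} J.~Bernstein, \emph{Second adjointness for representations of reductive $p$-adic groups}, manuscript (1987). See also D.~Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Soc. Math. France (2010), VI.9.

\bibitem[BFO]{BFO} R.~Bezrukavnikov, M.~Finkelberg, V.~Ostrik, \emph{Character $D$-modules via Drinfeld center of Harish-Chandra bimodules}, Invent. Math. \textbf{188} (2012).

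\bibitem[BK]{BK} R.~Bezrukavnikov, D.~Kazhdan, \emph{Geometry of second adjointness for $p$-adic groups}, Represent. Theory \textbf{19} (2015); arXiv:1112.6340.

\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o, Y.~Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. \textbf{138} (2016); arXiv:1412.6174.

\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002).

\bibitem[BuK]{BuK} C.~Bushnell, P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem[Ch]{Ch} L.~Chen, \emph{Nearby cycles on Drinfeld-Gaitsgory-Vinberg interpolation Grassmannian and long intertwining functor}, Duke Math. J. \textbf{172} (2023).

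\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On algebraic spaces with an action of $\mathbb G_m$}, arXiv:1308.2604.

\bibitem[Fi]{Fi} J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. \textbf{193} (2021); arXiv:1810.04198.

\bibitem[Gr]{Gr} F.~Grosshans, \emph{Contractions of the actions of reductive algebraic groups in arbitrary characteristic}, Invent. Math. \textbf{107} (1992).

\bibitem[Ka]{Ka} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019); arXiv:1602.03144.

\bibitem[KS]{KS} M.~Kamgarpour, T.~Schedler, \emph{Geometrization of principal series representations of reductive groups}, Ann. Inst. Fourier \textbf{65} (2015).

\bibitem[KY]{KY} J.-L.~Kim, J.-K.~Yu, \emph{Construction of tame types}, Progr. Math. \textbf{323} (2017); arXiv:1612.04204.

\bibitem[Kn]{Kn} F.~Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. \textbf{116} (1994).

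\bibitem[SV]{SV} Y.~Sakellaridis, A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[SW]{SW} Y.~Sakellaridis, J.~Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. \textbf{35} (2022); arXiv:2009.03943.

\bibitem[Sch1]{Sch1} S.~Schieder, \emph{Picard-Lefschetz oscillators for the Drinfeld-Lafforgue-Vinberg degeneration for $\SL_2$}, Duke Math. J. \textbf{167} (2018); arXiv:1411.4206.

\bibitem[Sch2]{Sch2} S.~Schieder, \emph{Geometric Bernstein asymptotics and the Drinfeld-Lafforgue-Vinberg degeneration for arbitrary reductive groups}, arXiv:1607.00586.

\bibitem[St]{St} \emph{The Stacks Project}, chapter ``Formal Deformation Theory''.

\bibitem[W]{W} J.~Wang, \emph{On an invariant bilinear form on the space of automorphic forms via asymptotics}, Duke Math. J. \textbf{167} (2018); arXiv:1609.00400.

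\bibitem[Yu]{Yu} J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).

\end{thebibliography}

\end{document}
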